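\documentclass{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bp}{\noindent{\it Proof. }}
\newcommand{\ep}{\hfill$\square$\medskip}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\SL{\mathrm{SL}}
\def\Mod{\mathrm{Mod}}
\def\End{\mathrm{End}}
\def\Out{\mathrm{Out}}
\def\Tr{\mathrm{Tr}}

\begin{document}
\begin{center}
{\bf\LARGE Monodromy of the parabolic Hitchin connection}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the monodromy of the Hitchin connection on parabolic theta functions of rank $r$, for all weights, all genera $g\geq5$ and all levels above a bound depending only on $r$. It is as large as tensorization, Hecke modifications and duality allow. The proof combines a degree inequality for the multiplication of theta functions with a semiclassical study of the Knizhnik--Zamolodchikov equation. As a special case, we decompose Hitchin's original local system into irreducible summands.
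\end{abstract}

\section{Introduction}

Hitchin \cite{Hit} constructed a projectively flat connection on the bundle of non-abelian theta functions over the moduli space of curves. Algebraic constructions in the parabolic case were given by Biswas--Mukhopadhyay--Wentworth \cite{BMW1} and by Ouaras \cite{Oua}. Theta functions are conformal blocks \cite{BL,Pau,LS}, and for trivial determinant the connection is that of Tsuchiya--Ueno--Yamada \cite{TUY}, by \cite{Las,BMW2}. Andersen--Ueno \cite{AU} identified its monodromy with the Reshetikhin--Turaev representation of the mapping class group.

The monodromy is infinite in general \cite{Fun,Mas,LPS} and asymptotically faithful \cite{And}. Precise results concern rank two, and mostly levels $k$ with $k+2$ prime. In that case Roberts \cite{Rob} proved irreducibility, Larsen--Wang \cite{LW} proved density of the $\mathrm{SO}(3)$ part, and Detcherry--Godfard--Santharoubane \cite{DGS} extended density to arbitrary weights for $g\geq3$. Irreducibility at some composite levels was studied by Korinman \cite{Kor}, and with a marked point of fundamental weight by Koberda--Santharoubane \cite{KS}. In rank $r\geq 3$, Andersen--Fjelstad \cite{AF} showed that the representation of a closed surface is reducible. To our knowledge, neither its decomposition nor the closure of its image was known for large levels.

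\paragraph{Setting of the problem:} Let $\Sigma$ be a closed oriented surface of genus $g$ with $N$ marked points, carrying weights $\vec\lambda$ of level $k$ for $\SL_r$. Let $V=V_k(\Sigma;\vec\lambda)$ be the space of parabolic theta functions, with the projective action of $\Mod(\Sigma)$ given by the connection of \cite{TUY}. We allow all weights of the closed alcove, which includes the case of a non-trivial determinant. Tensorization by $r$-torsion line bundles, Hecke modifications and duality give a group $H$ of symmetries of $V$, finite modulo scalars (Definition \ref{def:H}). It commutes with a subgroup $\Gamma_H\subset\Mod(\Sigma)$ of finite index. Hence $\Gamma_H$ acts projectively on the multiplicity spaces $M_\pi$ in the isotypic decomposition
$$V=\bigoplus_\pi\pi\otimes M_\pi$$
under $H$.

\paragraph{Question:} Is the monodromy subject to any constraint other than these symmetries?

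\paragraph{Motivation:} For classical theta functions the monodromy is finite. In the non-abelian case, the monodromy group tells which subspaces and tensors of $V$ can be defined independently of the complex structure of the curve. The arguments at prime level start from the fact that the eigenvalues of a Dehn twist distinguish the weights. In rank $r\geq3$ there are about $k^{r-1}$ weights and only $O(k)$ eigenvalues, so another method is needed. Our results are the following.\medskip

\noindent\textbf{Theorem \ref{main1}:} \emph{For every $r\geq2$ there is an integer $k_0(r)$ with the following property. For all $k\geq k_0(r)$, $g\geq5$, $N\geq0$ and $\vec\lambda$, the image of $\Gamma_H$ is Zariski dense in $\prod_\pi\mathrm{PGL}(M_\pi)$. Every endomorphism of $V$ commuting with a finite index subgroup of $\Mod(\Sigma)$ is a linear combination of elements of $H$.}\medskip

\noindent\textbf{Theorem \ref{main2}:} \emph{Let $N=0$, $g\geq5$ and $k\geq k_0(r)$. Let $n$ be the number of divisors of $r/2$ if $r$ is even and $k$ is odd, and of $r$ otherwise. Then $V$ is the sum of $n$ (if $r=2$) or $2n$ (if $r\geq3$) pairwise non-isomorphic irreducible representations of $\Mod(\Sigma)$.}\medskip

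The main difficulty is to exclude flat subbundles whose factorization weights are large along every curve. In Section \ref{s:support} we multiply a flat subbundle by theta functions of very high level and compare degrees over a complete curve. This shows that its weights come within $O(k^{1-3\eta})$ of every admissible weight, for some $\eta>0$. We thus reach subsurfaces of genus zero on which deep commutators of braids are close to the identity. In Section \ref{s:KZ} we use their logarithms to descend to bounded weights. In Sections \ref{s:handle} and \ref{s:comm}, a handle with bounded weight is moved around the surface to compute the commutant of $V\otimes V$. Density then follows from Larsen's alternative \cite{Kat}.

Several ideas are borrowed. The behaviour of the product of conformal blocks at a node was studied by Manon \cite{Man}, and our volume estimate imitates Okounkov \cite{Oko}. Commutators close to the identity are used as by Zassenhaus and Ghys \cite{Ghy}. Point-pushing maps are turned into skein operators in \cite{KS}.

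\section{Conformal blocks and their symmetries}

\subsection{Conformal blocks}

Let $G$ be $\SL_r$ or $\SL_r\times\SL_r$. In the second case both factors have level $k$, weights are pairs, and blocks are tensor products of two blocks for $\SL_r$. We write $\Phi\subset Q\subset P$ for the roots, the root lattice and the weight lattice, and $V_\mu$ for the irreducible $G$-modules. Roots have square length $2$, and $\theta$ is the highest root of a simple factor. A weight of level $k$ for $\SL_r$ is a sum of $k$ affine fundamental weights $\Lambda_a$, $a\in\ZZ/r$, whose multiplicities we call its \emph{coefficients}. Put
$$\hbar=\frac1{k+r},\qquad h_\mu=\frac\hbar2\langle\mu,\mu+2\rho\rangle,\qquad t_\mu=e^{2\pi ih_\mu},$$
and let $d_\mu\geq1$ be the quantum dimension. Marked points carry tangent vectors and are also viewed as boundary circles. Mapping classes act through the usual central extension. We use three known facts.

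\paragraph{(V1) Factorization \cite{AU,Bla,Wen,Tur}.} The spaces $V(\Sigma;\vec\lambda)$ form the Reshetikhin--Turaev modular functor of the unitary modular category of $G$ at level $k$. Disjoint simple curves $\gamma_1,\dots,\gamma_e$ split $V$ orthogonally into \emph{sectors}, indexed by \emph{labels} $\vec\mu$. Each sector is the block of the cut surface, and the Dehn twist $T_{\gamma_j}$ acts on it by $t_{\mu_j}$.

\paragraph{(V2) Sewing \cite{TUY,BK,Loo}.} The blocks form a vector bundle on the stack of stable curves. Choose local frames of the determinant of the Hodge bundle and of the cotangent lines at the marked points. They lift the connection to a flat unitary connection over the smooth curves. Multiplying the frames by units $u_0,u_i$ multiplies flat sections by $u_0^{\pm c_k/2}\prod u_i^{\pm h_{\lambda_i}}$, with universal signs and $c_k=k\hbar\dim G$. Near a nodal curve with smoothing parameters $q_j$, the sewing series $\widetilde\varphi$ of the blocks $\varphi$ of the normalization converge and trivialize the bundle. Up to a unit, the flat sections of the sector $\vec\mu$ have the form $\prod q_j^{h_{\mu_j}}\cdot\widetilde\varphi$.

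\paragraph{(V3) Multiplication \cite{Pau,LS,Man}.} On a smooth curve, blocks are sections of line bundles on the integral stack of quasi-parabolic $G$-bundles. Hence the product $V_k(\vec\lambda)\times V_m(\vec\lambda')\to V_{k+m}(\vec\lambda+\vec\lambda')$ has no zero divisors. In terms of integrable modules, it is the restriction of a tensor product to the Cartan components.\medskip

The \emph{support} of a subspace $U\subset V$ along $\gamma_1,\dots,\gamma_e$ is the set of $\vec\mu$ such that $U$ has non-zero projection on the sector $\vec\mu$. Given such a $\vec\mu$ and a component of the cut surface, we may apply a suitable linear form on the other tensor factors. We get a non-zero subspace of the block of this component, which we call a \emph{restriction} of $U$. A mapping class supported in the component which preserves or fixes $U$ also preserves or fixes the restriction.

The graphical calculus gives two formulas on the four-holed sphere.
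\begin{enumerate}
\item[(F1)] The unit vector of $V(S^2;\mu,\nu,\nu^*,\mu^*)$ with label $0$ around $(\nu,\nu^*)$ has a component of square norm $N_{\mu\nu}^{\mu'}d_{\mu'}/d_\mu d_\nu$ with label $\mu'$ around $(\mu,\nu)$.
\item[(F2)] Two unit vectors having invertible labels on two curves which meet twice have a scalar product of modulus $1/d_\nu$, where $\nu$ is any boundary weight.
\end{enumerate}

\subsection{Symmetries}

Let $Z$ be the group of invertible objects, or simple currents. For $\SL_r$ these are the $k\Lambda_a$. The double braiding identifies $Z$ with the dual of $P/Q$. We fix a disc $D\subset\Sigma$ containing the marked points, and assume $\sum\lambda_i\in Q$, since otherwise $V=0$.

\paragraph{Tensorization.} Let $G=\SL_r$ and $J=k\Lambda_1$. A link in $(\Sigma\setminus D)\times[0,1]$ coloured by $J$ acts by $t_J^{\mathrm{writhe}}w(a)$, where $w(a)$ depends only on its class $a\in H_1(\Sigma,\ZZ)$ (compare \cite{AF}). For $f\in\Mod(\Sigma\setminus D)$ we have
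\begin{equation}\label{heis}
w(a)w(b)=t_J^{a\cdot b}w(a+b),\qquad w(ra)=1,\qquad fw(a)f^{-1}=w(fa),\qquad t_J^r=(-1)^{k(r-1)}.
\end{equation}
For $\SL_r\times\SL_r$, $a$ is a pair of classes. The loops along a curve $\gamma$ record the class modulo $Q$ of its label. A loop crossing $\gamma$ once multiplies this label by a simple current.

\paragraph{Hecke modifications.} Simple currents with $J_1\cdots J_N=1$ give an isomorphism $\bigotimes\lambda_i\to\bigotimes J_i\lambda_i$, defined up to a scalar. Inserted in $D$, it gives an isomorphism of blocks.

\paragraph{Duality.} A diagram automorphism $\sigma\in\Out(G)$ is a ribbon autoequivalence. It gives a $\Mod(\Sigma)$-isomorphism $V(\vec\lambda)\to V(\sigma\vec\lambda)$, compatible with factorization.\medskip

These are the counterparts of the basic transformations of parabolic bundles in \cite{AG}. We call \emph{symmetry} a composite of these maps and of non-zero scalars. Up to a scalar, a graph coloured by simple currents depends only on its homology class relative to the marked points. Hence symmetries are finite in number modulo scalars, and are permuted by $\Mod(\Sigma)$.

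\begin{definition}\label{def:H}
For $G=\SL_r$, $H$ is the group of symmetries from $V(\Sigma;\vec\lambda)$ to itself, and $\Gamma_H$ is its centralizer in $\Mod(\Sigma)$.
\end{definition}

The index of $\Gamma_H$ is finite, because an automorphism of $H$ which is trivial on $\CC^*$ and on $H/\CC^*$ is given by a character of $H/\CC^*$.

\subsection{Some non-vanishing results}

The following statements for $\SL_r$ will be applied to each factor of $G$.

\begin{lemma}\label{nonzero}
\begin{enumerate}
\item If $g\geq1$ and $\sum\lambda_i\in Q$, then $V(\Sigma;\vec\lambda)\neq0$.
\item If two coefficients of $\nu$ are at least $j$, then $j\theta$ occurs in the fusion product $\nu\otimes\nu^*$.
\item There is $\varepsilon>0$ such that, for $k$ large, $V(S^2;\vec\lambda)\neq0$ whenever $\sum\lambda_i\in Q$ and three of the $\lambda_i$ have all their coefficients within $\varepsilon k$ of $k/r$.
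\end{enumerate}
\end{lemma}

\bp We multiply blocks of low level, using (V3).

1. By factorization we may take $g=N=1$. Write $\lambda=\sum_{j=1}^k\Lambda_{a_j}$ and $s_j=a_1+\dots+a_j$, so that $s_k=s_0=0$. At level one $\Lambda_{s_{j-1}}\otimes\Lambda_{a_j}=\Lambda_{s_j}$. Hence $\mu=\sum\Lambda_{s_j}$ occurs in $\mu\otimes\lambda$.

2. At level two, let $\mu=\Lambda_a+\Lambda_b$ with $a\neq b$, and let $X$ be the standard representation. Then $X\otimes\mu$ has two constituents and $X\otimes X^*=0\oplus\theta$, so $\theta$ occurs in $\mu\otimes\mu^*$. We multiply $j$ such blocks by level one blocks of weights $(\Lambda_c,\Lambda_c^*,\Lambda_0)$.

3. By fusion we may take $N=4$, the first three weights being the special ones. It suffices to find integers $n(a,b,c,d)\geq0$, supported on $a+b+c+d=0$, whose four marginals are the coefficients of the $\lambda_i$. Let $m_d$ be the coefficients of $\lambda_4$, and choose $d_0$ with $m_{d_0}\geq k/r$. Start from $m_d/r^2$, rounded so that the last marginal is exact. The errors $e_1,e_2,e_3$ in the other marginals are $O(\varepsilon k+1)$. Each has sum zero, and $\sum_aa(e_1+e_2+e_3)(a)\equiv0\bmod r$.

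If functions $f_i:\ZZ/r\to\mathbb R/\ZZ$ satisfy $f_1(a)+f_2(b)+f_3(c)=0$ on $a+b+c=-d_0$, they are affine with the same linear part. They therefore annihilate $(e_1,e_2,e_3)$. By duality, the errors are the marginals of an integer array of size $O(\varepsilon k+1)$ on the slice $d=d_0$. Correcting by this array preserves positivity if $\varepsilon$ is small. \ep

\section{Support of a flat subbundle}\label{s:support}

From now on, and until the end of Section \ref{s:comm}, $G=\SL_r\times\SL_r$. In this section we fix a marked surface $\Sigma$, a subgroup $\Gamma'\subset\Mod(\Sigma)$ of finite index, and disjoint curves $\gamma_1,\dots,\gamma_e$ cutting $\Sigma$ into pieces of negative Euler characteristic. Constants depend only on these data and on $r$. We call $\vec\mu_0$ \emph{admissible} if the sector $t\vec\mu_0$ of $V_{tk}(\Sigma;t\vec\lambda)$ is non-zero for some $t\geq1$.

\begin{theorem}\label{support}
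There are $C,\eta>0$ with the following property. For all $k$ and $\vec\lambda$, the support of a non-zero $\Gamma'$-invariant subspace $U\subset V_k(\Sigma;\vec\lambda)$ comes within $Ck^{1-3\eta}$ of every admissible $\vec\mu_0$.
\end{theorem}

For $\mu$ of level $k$ and $\nu$ of level $m$, put $h(\mu,\nu)=h_\mu+h_\nu-h_{\mu+\nu}$, each term being taken at its own level. Since $h_\mu=|\mu|^2/2k+O(1)$, we have uniformly
\begin{equation}\label{coset}
h(\mu,\nu)=\frac{km}{2(k+m)}\left|\frac\mu k-\frac\nu m\right|^2+O(1).
\end{equation}

\begin{lemma}\label{node}
Near a nodal curve, let $F,F'$ be flat sections of levels $k,m$ lying in the sectors $\vec\mu,\vec\nu$. Then $\|FF'\|=O(\prod_j|q_j|^{h(\mu_j,\nu_j)})$ for the flat metric at level $k+m$.
\end{lemma}

\bp We write the proof for one node. Decompose the tensor product of the integrable modules at the node under the diagonal affine algebra:
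$$\mathcal H_\mu\otimes\mathcal H_\nu=\bigoplus_{\xi,n}\mathcal H_\xi\otimes M_{\xi,n},$$
where $n$ is the degree of the highest weight vector. The sewing element decomposes accordingly. Hence $\widetilde\varphi\,\widetilde{\varphi}'=\sum q^n\widetilde\varphi_{\xi,n}$, where $\varphi_{\xi,n}$ is a block of label $\xi$, obtained by taking the trace over $M_{\xi,n}$.

Let $\Lambda$ be the affine highest weight of the Cartan component and $\Lambda'\leq\Lambda$ that of the component $(\xi,n)$. Both are dominant, so
$$|\Lambda+\widehat\rho|^2-|\Lambda'+\widehat\rho|^2=\langle\Lambda+\Lambda'+2\widehat\rho,\Lambda-\Lambda'\rangle\geq0.$$
This reads $h_\xi-n\leq h_{\mu+\nu}$. By (V2), $\|\widetilde\varphi_{\xi,n}\|=O(|q|^{-h_\xi})$, and the lemma follows. \ep

\noindent{\it Proof of Theorem \ref{support}.} Choose a generically smooth family of stable pointed curves over a smooth projective curve $B$, whose fibre at a point $b_0$ is obtained by pinching the $\gamma_j$. After a finite base change its monodromy lies in $\Gamma'$. Thus $U$ defines a flat subbundle over the locus of smooth fibres.

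Let $t\geq1$, $m=tk$ and $R=\dim V_m(t\vec\lambda)$. Let $R_{\vec\nu}$ be the dimension of the sector $\vec\nu$ of this space. Using the frames of (V2), define locally on $B$
$$u=\frac1R\max_{F\in U,\ \|F\|=1}\log\left\|{\textstyle\bigwedge^R}\big(F\cdot:V_m(t\vec\lambda)\to V_{k+m}((t+1)\vec\lambda)\big)\right\|.$$
This function is finite by (V3). It is subharmonic, because multiplication is holomorphic in flat unitary frames. A change of frames adds to $u$ a combination of the $\log|u_i|$, with coefficients $\pm(c_k+c_m-c_{k+m})/2$ and $\pm h(\lambda_i,t\lambda_i)$. These are $O(1)$ by \eqref{coset}. So $u$ is a singular metric on a real line bundle of degree $O(1)$ on $B$.

Let $\tau$ be a coordinate at a point $b$ with singular fibre. Apply Lemma \ref{node} to a basis of $V_m$ adapted to the sectors, and use Hadamard's inequality. We get $u\leq o_b\log|\tau|+\mathrm{const}$, where $o_b\geq-C$ for all $b$, and
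$$o_{b_0}\geq\frac k4\sum_{\vec\nu}\frac{R_{\vec\nu}}R\,\mathrm{dist}(\vec\nu/m,\mathcal S)^2-C,\qquad\mathcal S=\tfrac1k\,\mathrm{supp}\,U.$$
By the Poincar\'e--Lelong formula, $\sum o_b$ is at most the degree. Therefore
\begin{equation}\label{mean}
\sum_{\vec\nu}\frac{R_{\vec\nu}}R\,\mathrm{dist}(\vec\nu/m,\mathcal S)^2\leq\frac Ck .
\end{equation}

It remains to choose $t$. Suppose that the sector $t_0\vec\mu_0$ is non-zero, and let $M\geq2$ be an integer. By the Verlinde formula, $\dim V_{tk}(t\vec\lambda)$ grows at most like $t^D$, with $D$ independent of $k$ and $\vec\lambda$. Hence there is some $t'=t_0M^j$ such that $t=Mt'$ satisfies
$$\dim V_{t'k}(t'\vec\lambda)\geq M^{-D-1}\dim V_{tk}(t\vec\lambda).$$
On the cut surface, multiplication by a non-zero vector of the sector $(t-t')\vec\mu_0$ embeds each sector $\vec\nu'$ of level $t'k$ into the sector $\vec\nu'+(t-t')\vec\mu_0$ of level $m$. So the $\vec\nu$ with $|\vec\nu/m-\vec\mu_0/k|\leq C/M$ have total weight at least $M^{-D-1}$ in \eqref{mean}. This gives
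$$\mathrm{dist}(\vec\mu_0/k,\mathcal S)\leq C/M+C(M^{D+1}/k)^{1/2}.$$
We take $M$ of order $k^{1/(D+3)}$. \ep

We shall use the theorem for finitely many configurations only, and we fix one $\eta$ valid for all of them. Put
$$L=\lfloor k^{1-\eta}\rfloor,\qquad\ell=\lfloor k^{1-2\eta}\rfloor.$$
The error in Theorem \ref{support} is then $o(\ell)$.

\section{Knizhnik--Zamolodchikov connection with small weights}\label{s:KZ}

Let $K=\mathrm{SU}(r)^2$. We view a real weight $\alpha$ as a Hermitian element of $\g$, with $K$-orbit $O_\alpha$.

\begin{lemma}\label{generate}
There are dominant integral weights $\alpha,\beta$ with $(V_\alpha\otimes V_{\alpha^*}\otimes V_\beta)^G\neq0$, such that $y_1$ and $y_2$ generate $\g$ at every point of
$$\mathcal B=\{(y_1,y_2,y_3)\in O_\alpha\times O_{\alpha^*}\times O_\beta:\ y_1+y_2+y_3=0\}.$$
\end{lemma}

\bp The sum map $O_\alpha\times O_{\alpha^*}\to i\,\mathrm{Lie}(K)$ is submersive at pairs with trivial common centralizer. Hence $\mathcal B\neq\emptyset$ on a non-empty open set of real $(\alpha,\beta)$. Choose a point of this set with rationally independent coordinates.

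The closed connected group generated by $iy_1,iy_2$ then contains a maximal torus, so it is a Levi subgroup of $K$. If it were proper, it would have a non-trivial character. Evaluating its differential on $y_1+y_2+y_3$ would give a rational relation between the coordinates. So this group is $K$, and since $K$ is semisimple, $y_1,y_2$ generate $\g$.

By compactness the property persists for nearby $(\alpha,\beta)$, which we may take rational. A suitable multiple is integral and has invariants \cite{GS}. \ep

In this section $k$ runs through an infinite sequence. We consider a sphere with a fixed number of marked points, of weights
$$(\lambda_1,\lambda_2,\lambda_3)=L(\alpha,\alpha^*,\beta)+o(L),\qquad\lambda_i=O(\ell)\quad(i\geq4).$$
Let $\mathcal F_i$ be the group generated by the $2r$-th powers of the pushes of the point $i$ along simple loops around one other point.

\begin{proposition}\label{KZ}
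For each $k$, let $U\neq0$ be a subspace of the block, invariant under the $2r$-th powers of all Dehn twists. Fix a dominant weight $Y\in Q$. The following hold for $k$ large.
\begin{enumerate}
\item If $\lambda_4\neq0$, then $[\mathcal F_4,[\mathcal F_4,\mathcal F_4]]$ does not act trivially on $U$.
\item If $(\lambda_4,\lambda_5)=(Y,Y^*)$, the support of $U$ along a curve surrounding $I=\{4,5\}$ contains $0$.
\item If $(\lambda_4,\lambda_5,\lambda_6)=\ell(\alpha,\alpha^*,\beta)+o(\ell)$ and $\lambda_4+\lambda_5+\lambda_6\in Q$, the support of $U$ along a curve surrounding $I=\{4,5,6\}$ contains $Y$.
\end{enumerate}
\end{proposition}

As the weights are $o(k)$, the block is the whole space of invariants $E\subset\mathcal T=\bigotimes V_{\lambda_i}$. The connection is
$$d-\hbar\sum_{i<j}\Omega_{ij}\,d\log(z_i-z_j),\qquad\Omega_{ij}=\sum_ax_i^ax_j^a,$$
where the $x_i^a$ are an orthonormal Hermitian basis of $\g$, acting on the $i$-th factor. Throughout this section we use the standard norm of $\mathcal T$, not the flat one. A quantity is \emph{negligible} if it is $O(k^{-A})$ for all $A$.

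We put $I=\{4\}$ in case 1. We take as base point $z_i=\tau_ku_i$ for $i\in I$, where $\tau_k=\exp(-\log^2k)$, the $u_i$ and the other $z_j\neq0$ being fixed. The given curve may be assumed to be a circle around this cluster. We view $U$ in the fibre $E$ at the base point, and denote by $\Pi$ the orthogonal projector of $\mathcal T$ onto $U$.

\subsection{Logarithms of commutators}

\begin{lemma}\label{log}
Fix $i$, a number $A$, and a Lie monomial $w$ of degree $n\geq3/\eta$ in the $\Omega_{ij}$, $j\neq i$. Then $w$ is within $O(k^{-A})$ of a linear combination of operators $\log M$, where the $M$ are monodromies of elements of $[\mathcal F_i,[\mathcal F_i,\mathcal F_i]]$ with $\|M-1\|<1/2$. In particular $[w,\Pi]$ is negligible.
\end{lemma}

\bp A commutator with $\Omega_{ij}$ turns a monomial of degree $p$ in the $x^a$ into $O(p)$ monomials of degree $p+1$. Hence a left-normed Lie monomial of degree $p$ has norm at most $C^pp!L^{p+1}$.

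Choose simple loops of $z_i$ around the other points, of length at most $\Lambda=k^{o(1)}$ for the metric $\sum_j|d\log(z_i-z_j)|$. Let $f$ be the iterated commutator of their $2r$-th powers corresponding to $w$. Let $M(\zeta)$ be its monodromy when $\hbar$ is replaced by $\zeta\hbar$. Then $M(\zeta)=1+c(\zeta\hbar)^nw+O(\zeta^{n+1})$, with a constant $c\neq0$.

The operator $\zeta M'(\zeta)M(\zeta)^{-1}$ is the integral along $f$ of the connection form, transported by the adjoint connection. Expand it in iterated integrals. Its term of degree $p$ in $\zeta$ vanishes for $p<n$, and has norm at most
$$(C|\zeta|\hbar\Lambda)^p\,p!\,L^{p+1}/(p-1)!.$$
On the disc $|\zeta|\leq k^{\eta/2}$ the sum is $O(k^{1-n\eta/2+o(1)})$, which tends to $0$. So $M(\zeta)$ tends to $1$ on this disc, and its logarithm is holomorphic and bounded there. The Taylor coefficients of the logarithm are Lie polynomials \cite{Che}. For every fixed $m$, Cauchy's estimate gives
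$$\log M(1)=c\hbar^nw+\sum_{n<p\leq m}\hbar^pw_p+O(k^{-m\eta/2}),$$
where $w_p$ is a Lie polynomial of degree $p$ with coefficients bounded by $k^{o(1)}$.

By descending induction on $n\leq m$, the operator $\hbar^nw$ is within $O(k^{-m\eta/2+o(1)})$ of a combination of such logarithms. It suffices to take $m$ large. For the last assertion, the logarithms preserve $U$, and $w^*=\pm w$. \ep

Put $x^a=\sum_{i\in I}x_i^a$ and $\Delta=\sum_a(x^a)^2$. Let $P_\nu$ be the projector onto the $V_\nu$-isotypic part for this action of $\g$.

\begin{lemma}\label{boundary}
Up to a scalar and a negligible error, the twist around $I$ acts by $e^{\pi i\hbar\Delta}$. If a fixed weight $\nu$ is not in the support of $U$ along this curve, then $P_\nu\Pi$ is negligible.
\end{lemma}

\bp Let $z_i=\tau u_i$ for $i\in I$. After removing a scalar factor, the equation is
$$\Psi'=\Big(\frac{\hbar\Delta}{2\tau}+b(\tau)\Big)\Psi,$$
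with $b$ holomorphic and $\|b\|=O(k)$. Around $|\tau|=\tau_k$ the unperturbed evolution is unitary, which gives the first assertion.

The solutions in the sector $\mu$ are $\tau^{h_\mu}(v+O(\tau))$ with $v=P_\mu v$, and $h_\nu<1/2$ for $k$ large. So for $\Psi\in U$ we have $\tau^{-h_\nu}P_\nu\Psi\to0$ as $\tau\to0$. Since $\Delta\geq0$, we also have $\|\Psi(\tau)\|\leq2\|\Psi(\tau_k)\|$ on $(0,\tau_k]$. Integrating $(\tau^{-h_\nu}P_\nu\Psi)'=\tau^{-h_\nu}P_\nu b\Psi$ gives $\|P_\nu\Psi(\tau_k)\|\leq Ck\tau_k\|\Psi(\tau_k)\|$. \ep

\subsection{Classical limit}

We take limits along a non-principal ultrafilter. On the Hilbert ultraproduct of the spaces $\mathcal T$, the operators $y_j^a=x_j^a/L$, $j\leq3$, commute. The action of the centre of the enveloping algebra shows that their joint spectrum lies in $O_\alpha\times O_{\alpha^*}\times O_\beta$. Let $\mathcal T_\infty$ be the kernel of $y_1+y_2+y_3$. It contains the limits of bounded sequences in $E$. The algebra $C(\mathcal B)$ acts on it, commuting with all operators on the factors $i\geq4$.

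Since $\g$ is perfect and $\mathcal B$ is compact, there are finitely many Lie monomials $f$ in two letters, of degree at least $3/\eta$, whose values $F_f=f(y_1,y_2)$ span $\g$ at every point of $\mathcal B$. Here we use the bracket $i[\ ,\ ]$, which preserves Hermitian elements. Let $s=|\lambda_4|$, $1$ or $\ell$ in cases 1, 2 or 3 respectively. For $i\in I$ put
$$\xi_i^a=x_i^a/s,\qquad W_{i,f}=f(\Omega_{i1},\Omega_{i2})/sL^{\deg f}.$$
Each $W=W_{i,f}$ is Hermitian, and $[W,\Pi]$ is negligible by Lemma \ref{log}. Separating the terms linear in $x_i$, we find
\begin{equation}\label{symbol}
W_{i,f}=\sum_a\xi_i^aF_f^a+\frac sL\,(\text{a polynomial in the $\xi$ and $y$, with bounded coefficients}).
\end{equation}
Hence there are $\phi_f^a\in C(\mathcal B)$ such that
\begin{equation}\label{frame}
\xi_i^a=\sum_f\phi_f^aW_{i,f}\qquad\text{on }\mathcal T_\infty.
\end{equation}
In case 3 the $\xi_i^a$ also commute in the limit. Their joint spectrum lies in $\mathcal X=O_\alpha\times O_{\alpha^*}\times O_\beta$. By Lemma \ref{generate}, the adjoint group of $K$ acts freely on the non-empty set $\mathcal X_0=\{\xi_4+\xi_5+\xi_6=0\}$. Let $P_{\leq R}$ be the spectral projector for $\Delta\leq R^2$.

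\begin{lemma}\label{descent}
In case 3, there is a fixed $R$ such that $P_{\leq R}\Pi$ is not negligible.
\end{lemma}

\bp Put $\partial_W=i[W,\cdot]$. As $\dim\mathcal T$ is polynomially bounded in $k$, $\Tr(\Pi\,\partial_WA)$ is negligible for every polynomially bounded operator $A$.

\emph{Step 1.} The states $\Tr(\Pi\,\cdot)/\Tr\,\Pi$ converge to a probability measure on $\mathcal B\times\mathcal X$. By \eqref{symbol}, $\ell\partial_{W_{i,f}}$ converges on polynomials to the infinitesimal rotation of $\xi_i$ by $F_f$, the other variables being fixed. The measure is invariant under these flows. Its conditional measures over $\mathcal B$ are thus $K^3$-invariant, and charge every neighbourhood of $\mathcal X_0$. So for every $\varepsilon>0$, the subspace $\Delta\leq\varepsilon^2\ell^2/4$ carries in the limit a proportion $m(\varepsilon)>0$ of $\Tr\,\Pi$.

For an integer $p\geq1$ and $R\geq1$, put $S=(\Delta+R^2)^{1/2}$ and consider the state
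$$\omega(A)=\Tr(S^{-p-1}\Pi S^{-p-1}A)\big/\Tr(\Pi S^{-2p-2}).$$
Comparing the weight $S^{-2p-2}$ on $\Delta\geq\varepsilon^2\ell^2$ and on $\Delta\leq\varepsilon^2\ell^2/4$, we get
\begin{equation}\label{ineq1}
\lim\omega(\Delta/\ell^2)\leq\varepsilon^2+C4^{-p}/m(\varepsilon).
\end{equation}

\emph{Step 2.} The operators $D_W^a=\partial_Wx^a$ and $[x^b,D_W^a]$ are bounded, and $\partial_WD_W^a=O(1/\ell)$. Hence $\partial_W^2\Delta$ is bounded, and so is
$$A_W=(\partial_W\Delta)S^{-1}=2\sum_aD_W^ax^aS^{-1}+O(1/R).$$
These operators change the isotypic label by a bounded amount. Moving a fixed power of $S$ past them therefore costs $O(1/R)$. Now $\partial_WS^{-2}=-S^{-2}(\partial_W\Delta)S^{-2}$. Thus $\partial_W^2S^{-2p}$ is a sum of $p(p+1)$ terms quadratic in $\partial_W\Delta$ and of $p$ terms linear in $\partial_W^2\Delta$. We obtain
$$S^{p+1}(\partial_W^2S^{-2p})S^{p+1}=p(p+1)A_W^*A_W-p\,\partial_W^2\Delta+O_p(1/R).$$
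The value of $\omega$ on the left side is negligible. Hence
\begin{equation}\label{ineq2}
\lim\sum_W\omega(A_W^*A_W)\leq C/p+C_p/R.
\end{equation}

\emph{Step 3.} On $\mathcal B\times\mathcal X$, consider the Hermitian form in $v\in\g$
$$\sum_W\Big|\sum_aD_W^av_a\Big|^2+|\xi_4+\xi_5+\xi_6|^2|v|^2=\sum_{i,f}|\langle F_f,[\xi_i,v]\rangle|^2+|\xi_4+\xi_5+\xi_6|^2|v|^2.$$
It is positive definite at every point, because the $\xi_i$ generate $\g$ on $\mathcal X_0$. So it is at least $c|v|^2$ for some $c>0$. Apply this in $\mathcal T_\infty$ to the vectors $v_a=x^aS^{-1}e$, for any sequence of unit vectors $e\in E$. We get on $E$
$$\sum_WA_W^*A_W+\Delta/\ell^2\geq c\,\Delta S^{-2}-C/R-o(1).$$
If $P_{\leq R}\Pi$ is negligible, then $\lim\omega(\Delta S^{-2})\geq1/2$. With \eqref{ineq1} and \eqref{ineq2}, this gives
$$c/2\leq\varepsilon^2+C4^{-p}/m(\varepsilon)+C/p+C'_p/R.$$
This fails if we choose first $\varepsilon$ small, then $p$ large, then $R$ large. \ep

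\subsection{Proof of Proposition \ref{KZ}}

In each case we pass to a subsequence along which the assertion fails.

1. By Lemma \ref{log}, the $W_{4,f}$ annihilate any limit $v$ of unit vectors of $U$. By \eqref{frame}, $\xi_4^av=0$ for all $a$. This contradicts $\sum_a(\xi_4^a)^2\geq1$.

2. By Lemmas \ref{log} and \ref{boundary}, such a limit $v$ satisfies $P_0\,p(W)v=0$ for every non-commutative polynomial $p$. By \eqref{frame}, $P_0\,p(\xi)v=0$ for all $p$. But the $p(\xi)$ exhaust $\End(V_Y\otimes V_Y^*)$, so $v=0$, a contradiction.

3. Take $R$ as in Lemma \ref{descent}. For fixed $p$, the operator $P_Yp(W)$ vanishes outside finitely many eigenspaces of $\Delta$, independently of $k$. On these, the eigenvalues of $e^{2\pi ir\hbar\Delta}$ are at least $c/k$ apart. By interpolation,
$$P_Y\,p(W)P_{\leq R}=P_Y\,p(W)\,q(e^{2\pi ir\hbar\Delta})$$
for a polynomial $q$ of bounded degree with polynomially bounded coefficients. So $P_Yp(W)P_{\leq R}\Pi$ is negligible, by Lemmas \ref{log} and \ref{boundary}.

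Pass to a subsequence on which $\|P_{\leq R}\Pi\|\geq k^{-A}$. Normalizing, we obtain a unit vector $v\in\mathcal T_\infty$ with $P_{\leq R}v=v$ and $P_Yp(W)v=0$ for all $p$. By \eqref{frame}, $P_Yp(\xi)v=0$ for all $p$. Moreover $(\xi_4+\xi_5+\xi_6)v=0$. The $K$-translates of the vectors $p(\xi)v$ thus span a non-zero $K$-equivariant Hilbert $C(\mathcal X_0)$-module which does not contain $V_Y$. The centre of $K$ acts trivially on it, since $\lambda_4+\lambda_5+\lambda_6\in Q$. But the adjoint group acts freely on $\mathcal X_0$. By the slice theorem and Mackey's imprimitivity theorem, the module contains the regular representation of this group, hence $V_Y$. This is a contradiction. \ep

\section{Factorization along a handle}\label{s:handle}

In this section and the next, $\Sigma$ has one marked point, of arbitrary weight $\lambda$. We denote by $\Gamma\subset\Mod(\Sigma)$ the kernel of the action on $H_1(\Sigma,\ZZ/2r)$. It commutes with all $w(a)$, by \eqref{heis}. The lower bounds on $k$ will not depend on $g$ or $\lambda$.

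Let $\gamma$ be a non-separating curve in a one-holed torus $\mathsf T\subset\Sigma$. We write $e_Y\otimes V(\Sigma';\lambda)$ for the sector with label $Y$ on $\gamma$ and $0$ on $\partial\mathsf T$. Here $\Sigma'$ is obtained by replacing $\mathsf T$ by a disc.

\begin{proposition}\label{handle}
Fix a dominant $Y\in Q$, and let $g\geq4$ and $k$ be large. Let $U\subset V(\Sigma;\lambda)$ be a non-zero $\Gamma$-invariant subspace whose support along $\gamma$ lies in $Q$. Then $U$ has non-zero projection on $e_Y\otimes V(\Sigma';\lambda)$.
\end{proposition}

\bp By restriction we may assume $g=4$. Suppose that there are counterexamples with $k\to\infty$. Take a subsurface of genus three with one boundary curve, and cut its three handles. We get a seven-holed sphere, to which we assign the weights
$$(L\alpha,L\alpha^*,L\beta,\ \ell\alpha,\ell\alpha^*,\ell\beta,\ \ell\beta^*),$$
the third one being on the boundary curve. A curve around the holes $4,5,6$ is non-separating in $\Sigma$, so we can arrange that it is $\gamma$. These labels are admissible, with $t=r$, by Lemmas \ref{generate} and \ref{nonzero}(1). By Theorem \ref{support}, $U$ has a restriction to this sphere with weights within $o(\ell)$ of them. By Proposition \ref{KZ}(3), $Y$ lies in the support of $U$ along $\gamma$.

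Now project $U$ on the sector $Y$. Take a subsurface of genus two with one boundary curve which contains $\mathsf T$, and cut it along $\gamma$ and along its other handle. We apply Theorem \ref{support} on the surface cut along $\gamma$, aiming at the weights $(L\alpha,L\alpha^*,L\beta,Y,Y^*)$ on this five-holed sphere. Proposition \ref{KZ}(2) gives the label $0$ on $\partial\mathsf T$, a contradiction. \ep

For a non-separating curve $\gamma$, let $E_\gamma$ be the projector onto the sectors whose label is a simple current.

\begin{proposition}\label{vacuum}
For $g\geq3$ and $k$ large, every $\Gamma$-morphism $V(\Sigma;\lambda)\to V(\Sigma;\lambda')$ commutes with $E_\gamma$.
\end{proposition}

\bp Cutting along $\gamma$ creates two marked points. Let $\mathrm{Br}$ be their framed pure braid group, and let $\mathcal N$ be the third term of the lower central series of $\mathrm{Br}\cap\Gamma$. If the label is a simple current, a braid acts like its closure, hence by a multiple of some $w(a)$. By \eqref{heis}, $\mathcal N$ then acts trivially. It suffices to show that $\mathcal N$ fixes no non-zero vector in a sector $\nu\notin Z$, for then $E_\gamma$ is the projector onto the $\mathcal N$-invariants.

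Suppose that this fails along a sequence $k\to\infty$. The fixed vectors form a subspace invariant under the mapping class group of the cut surface. Restrict it to a subsurface of genus two with one boundary curve, containing the two new points. Cut off a torus adjacent to this boundary, and cut the remaining handle. We get a five-holed sphere containing the two points. There are two cases.

If in some factor of $G$ two coefficients of $\nu$ are at least $\ell$, we also cut along a curve around the two points. On the resulting four-holed sphere we aim at the weights $(L\alpha,L\alpha^*,L\beta+\ell\theta,\ell\theta)$. They are admissible by (V3) and Lemma \ref{nonzero}(1),(2).

Otherwise $\nu=J\nu'$ with $J\in Z$ and $0\neq\nu'=O(\ell)$. Applying at the outset a suitable $w(a)$, we may assume $J=1$. We then aim at the admissible weights $(L\alpha,L\alpha^*,L\beta,\nu,\nu^*)$.

In both cases $\mathcal F_4\subset\mathrm{Br}\cap\Gamma$. Theorem \ref{support} thus gives a restriction which contradicts Proposition \ref{KZ}(1). \ep

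\section{Flat morphisms for one marked point}\label{s:comm}

\begin{theorem}\label{onepoint}
For $g\geq5$ and $k$ large, every $\Gamma$-morphism $F:V(\Sigma;\lambda)\to V(\Sigma;\lambda')$ is a linear combination of the maps $w(a)\sigma$ with $\sigma\lambda=\lambda'$.
\end{theorem}

\subsection{Generic sectors}

We fix $Y=(r\omega_1,2r\omega_1)\in Q$. Its weights have multiplicity one and its stabilizer in $\Out(G)$ is trivial. The product $Y\otimes Y^*$ is multiplicity free, and contains the weight $\theta$ of each factor. With $x_\mu=\hbar(\mu+\rho)$, we have
\begin{equation}\label{twist}
t_{\mu+w}/t_\mu=\exp2\pi i\big(\langle x_\mu,w\rangle+\hbar|w|^2/2\big).
\end{equation}
Let $C_1$ be a large constant depending only on $r$. Choose an open ball $\mathcal O$ in the alcove, close enough to the barycentre for Lemma \ref{nonzero}(3) to apply, such that
\begin{equation}\label{generic}
2r\langle x,w\rangle\notin\ZZ\qquad\text{for all }x\in\overline{\mathcal O}\text{ and }w\in P\text{ with }0<|w|\leq C_1.
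\end{equation}
We call $\mu$ \emph{generic} if $x_\mu\in\mathcal O$.

Choose $g$ disjoint curves with planar complement. The classes of their labels modulo $Q$ define a homomorphism $\chi$ from a Lagrangian sublattice of $H_1(\Sigma,\ZZ)$ to $P/Q$. This gives a decomposition $V=\bigoplus V^\chi$, whose projectors are combinations of the $w(a)$. It suffices to prove the theorem on each $V^\chi$.

As $P/Q$ has two generators, we may replace the curves by another such system
$$\gamma_0,\gamma_1,\dots,\gamma_{g-4},\ \delta_1,\delta_2,\delta_3,$$
spanning the same sublattice, on which $\chi$ vanishes except possibly on $\delta_2,\delta_3$. Enclose the $\gamma_j$ in disjoint one-holed tori $\mathsf T_j$ avoiding the $\delta_i$, and put $s=\partial\mathsf T_0$. Replacing these tori by discs gives a surface $\Sigma_3$ of genus three. Cutting it along the $\delta_i$ gives a planar surface $\mathsf P$. For generic labels $\vec\mu$ on the $\delta_i$, in the classes $\chi$, put
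$$S=e\otimes V(\mathsf P;\vec\mu,\vec\mu^*,\lambda)\subset V^\chi,\qquad e=e_Y\otimes e_0\otimes\dots\otimes e_0.$$
This space is non-zero by Lemma \ref{nonzero}(3). Let $\mathcal A$ be the group algebra of the subgroup of $\Gamma$ supported away from the $\gamma_j$ and the $\delta_i$.

\begin{lemma}\label{skein}
Every endomorphism of $S$ is induced by an element of $\mathcal A$, which can be chosen to vanish on the corresponding spaces $S$ for all other values of $\lambda$. Moreover $\mathcal AS$ contains all vectors of the sector $(Y,0,\dots,0,\vec\mu)$ with label $\theta$ on $s$, for either factor of $G$.
\end{lemma}

\bp Omitting $\vec\mu$ and $\lambda$ from the notation, this sector is $\bigoplus_{\kappa\subset Y\otimes Y^*}V(\mathsf P;\kappa)$. For $k$ large, $t_\kappa=1$ only for $\kappa=0$. So the projector $p_0$ onto $S$ is a polynomial in $T_s\in\Gamma$. Let $X$ be the standard representation of one factor. The summands $\kappa=0,\theta$ together form $V(\mathsf P;X,X^*)$.

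We claim that every push of the point $X$ is induced by an element of $\mathcal A$ independent of $\lambda$. The group of pushes is generated by the loop around $X^*$ and by loops around the six boundary circles. Each generator is supported near an arc joining $s$ to such a circle $b$. Let $b'$ be the band sum of $b$ and $s$, and let $\mu,\mu'$ be the labels of $b,b'$. The push is given by endomorphisms of the spaces $V(S^2;\mu,X,X^*,\mu'^*)$.

By \eqref{twist} and \eqref{generic}, the projectors onto the different values of $\mu'$ are polynomials in $T_{b'}T_b^{-1}\in\Gamma$. If $\mu'\neq\mu$, the space has dimension at most one. If $\mu'=\mu$, it is a subspace of $V(S^2;\mu,Y,Y^*,\mu^*)$. The latter has a basis indexed by the labels $\mu+w$ around $(\mu,Y)$, where $w$ runs through the weights of $V_Y$. The $2r$-th power of the corresponding twist has distinct eigenvalues, and $p_0$ has no zero entry in this basis, by (F1). These two operators generate all endomorphisms. The claim follows.

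Now remove the marked point from $\mathsf P$ and thicken it to a handlebody. Ribbon graphs in a handlebody span the block of its boundary \cite{Tur}. Working in the chosen factor of $G$, they therefore span
$$\bigoplus_\lambda\End\,V(\mathsf P)\qquad\text{and}\qquad\mathrm{Hom}\big(V(\mathsf P),V(\mathsf P;X,X^*)\big).$$
Every such graph is a combination of tangles coloured by $X$ \cite{Bla,Sik}. By the Hecke relation and induction on the number of crossings, we may assume that the components are stacked and descending. A descending arc is the inclusion of $S$ followed by a push of $X$. A descending knot is the same map followed by $p_0$, up to a non-zero scalar. Applying this to both factors proves the lemma. \ep

Let $\delta'\subset\mathsf P$ be a curve separating one side of $\delta_1$ and both sides of $\delta_2$ from the other three circles and the marked point.

\begin{lemma}\label{cyclic}
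Every non-zero vector of $S$ generates $V^\chi$ under $\Gamma$.
\end{lemma}

\bp By Lemma \ref{skein}, such a vector generates $S$. Let $M\subset V(\Sigma_3;\lambda)^\chi$ be the set of $v$ such that $e\otimes v$ lies in the span of $\Gamma S$. It is invariant under the group $\Gamma$ of $\Sigma_3$.

Let $\mu_1'\in Q$ be generic. By Lemma \ref{nonzero}(3), the sector $\vec\mu$ meets the sector $(\mu_1',\mu_2,\mu_3)$ of the system $(\delta',\delta_2,\delta_3)$. By Lemma \ref{skein}, $M$ contains the latter. Returning in the same way to $(\delta_1,\delta_2,\delta_3)$, we can replace $\mu_1$ by any generic weight of its class. The same holds for $\mu_2$ and $\mu_3$. So the support of the orthogonal complement of $M$ contains no generic triple. By Theorem \ref{support} this complement is zero.

Thus the orthogonal complement of $\Gamma S$ in $V^\chi$ has zero projection on $e\otimes V(\Sigma_3;\lambda)$. It vanishes by Proposition \ref{handle}, applied successively to $\mathsf T_0,\dots,\mathsf T_{g-4}$. \ep

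Since $\mu_1\in Q$, Lemma \ref{nonzero}(3) gives a non-zero $v_0\in S$ with label $0$ on $\delta'$. As $g\geq5$, it also has label $0$ on $\gamma_1$. So $v_0$ has as a tensor factor the vector of a handlebody of genus three containing one core coloured by $Y$. Sliding the edges coloured by $0$, we represent this vector by a tetrahedral graph, with a square coloured by $Y$ and its two diagonals coloured by $0$.

The diagonal dual to $\gamma_1$ defines a four-holed sphere $\mathsf B\subset\Sigma$. It has $\gamma_0$ as one boundary curve, and $v_0$ has labels $Y,Y^*,Y,Y^*$ on its boundary. It contains a second curve $\gamma'$, non-separating in $\Sigma$ and meeting $\gamma_1$ twice, which also groups each $Y$ with a $Y^*$. By (F1),
\begin{equation}\label{angle}
E_{\gamma_1}E_{\gamma'}v_0=d_Y^{-2}v_0 .
\end{equation}

\subsection{Proof of Theorem \ref{onepoint}}

Let $F'$ be the composite of $F$ with the projector onto one sector of the system $(\gamma_j,\delta_i)$, and suppose $F'|_S\neq0$. By Lemma \ref{cyclic}, it suffices to show that $F'|_S$ is a multiple of some $w(a)\sigma$. The map $F'$ commutes with $\mathcal A$. By Lemma \ref{skein}, $S=p_0\mathcal AS$ is simple over $p_0\mathcal Ap_0$, so the unitary module $\mathcal AS$ is simple. Hence $F'$ is injective on $\mathcal AS$. Composing with the $w(a)$, we may multiply the labels of the target sector by arbitrary simple currents.

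\emph{The labels on the $\gamma_j$.} By Proposition \ref{vacuum}, the labels on $\gamma_1,\dots,\gamma_{g-4}$ are simple currents, so we may assume that they are $0$. Let $\nu$ be the label on $\gamma_0$. The component of $Fv_0$ with label $\nu$ on $\gamma_0$ is non-zero, and it satisfies \eqref{angle} by Proposition \ref{vacuum}. On the blocks of $\mathsf B$ with a boundary weight $\nu$, (F2) gives $\|E_{\gamma_1}E_{\gamma'}\|\leq|Z|/d_\nu$. Hence $d_\nu\leq r^2d_Y^2$.

The product $\nu\otimes\nu^*$ has at most $d_\nu^2$ constituents. By Lemma \ref{nonzero}(2), all coefficients of $\nu$ but one in each factor are therefore bounded. After multiplying by a simple current, $|\nu|$ is bounded in terms of $r$. We choose $C_1$ accordingly.

\emph{The labels on the $\delta_i$.} Let $\mu$ and $\mu'$ be the labels of $\delta_i$ in the source and in the target. Let $b$ be a side of $\delta_i$, and $b'$ its band sum with $s$. On both sides, the eigenspace $T_s=t_\theta$ is the part with label $\theta$ on $s$, in one of the two factors. Compare the spectra of $T_{b'}T_b^{-1}$ on these eigenspaces.

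By Lemmas \ref{skein} and \ref{nonzero}(3), all the numbers $e^{2\pi i(\langle x_\mu,\varphi\rangle+\hbar)}$, $\varphi\in\Phi$, occur in $\mathcal AS$. They are distinct and different from $1$. In the target, only $1$ and the analogous numbers for $\mu'$ can occur. So there is a permutation $\psi$ of $\Phi$ with
$$\langle x_{\mu'},\varphi\rangle\equiv\langle x_\mu,\psi\varphi\rangle\pmod\ZZ.$$
By \eqref{generic}, $\psi$ is odd and preserves sums of roots. Hence it is an automorphism of the root system. Thus $x_{\mu'}$ is conjugate to $\sigma_ix_\mu$ under the extended affine Weyl group, for some $\sigma_i\in\Out(G)$. Both points lie in the open alcove, so $\mu'\in Z\cdot\sigma_i\mu$. We may assume $\mu'=\sigma_i\mu$.

Next, $F'S$ has label $0$ on $s$, since $T_s$ fixes it and $\nu$ is bounded. Consider the $2r$-th power of the twist around $b$ and one side of $\gamma_0$, divided by $T_b^{2r}$. By (F1), the eigenvalues occurring in a non-zero vector of $S$ are exactly the $(t_{\mu+w}/t_\mu)^{2r}$, for all weights $w$ of $V_Y$. The same holds in $F'S$, with $\sigma_i\mu$ and $V_\nu$. By \eqref{twist} and \eqref{generic}, $V_\nu$ and $V_{\sigma_iY}$ have the same set of weights. So $\nu=\sigma_iY$, and $\sigma_i=\sigma$ does not depend on $i$.

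\emph{Conclusion.} The map $\sigma^{-1}F'$ commutes with $\mathcal A$ and sends $S$ to the corresponding space for the weight $\sigma^{-1}\lambda'$. By Lemma \ref{skein}, $\sigma^{-1}\lambda'=\lambda$ and $\sigma^{-1}F'|_S$ is a scalar. \ep

\begin{lemma}\label{infinite}
For $g\geq5$ and $k$ large, $\Gamma$ has infinite projective image on every non-zero submodule of $V(\Sigma;\lambda)$.
\end{lemma}

\bp Otherwise some $V^\chi$ has a non-zero quotient with finite projective image. The image $v$ of $v_0$ in it is non-zero, by Lemma \ref{cyclic}. Let $A=T_{\gamma_1}^{2r}$ and $A'=T_{\gamma'}^{2r}$, acting on the space they generate from $v$. The labels inside $\mathsf B$ are bounded, so both are $1+O(1/k)$.

By the lemma of Frobenius used in the proof of Jordan's theorem, elements of a finite unitary group which are close to $1$ commute. So $\mathrm{Ad}\,A$ and $\mathrm{Ad}\,A'$ commute, and the commutator of $A$ and $A'$ is a scalar. This scalar preserves the spectrum of $A$, so it equals $1$. But $E_{\gamma_1}$ and $E_{\gamma'}$ are here polynomials in $A$ and $A'$ respectively, and they do not commute, by \eqref{angle}. \ep

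\section{Monodromy for parabolic non-abelian theta functions}

\begin{lemma}\label{independent}
Let $G=\SL_r\times\SL_r$, $g\geq2$, $\lambda\in Q$ and $k$ large. The maps $w(a)\sigma:V(\Sigma;\lambda)\to\bigoplus_{\lambda'}V(\Sigma;\lambda')$, for $a$ modulo $r$ and $\sigma\in\Out(G)$, are linearly independent.
\end{lemma}

\bp Take $g$ disjoint curves with planar complement. By Lemma \ref{nonzero}(3), each class $\chi$ contains a non-zero sector with generic labels. By \eqref{generic}, these labels have trivial stabilizer in $Z^g\rtimes\Out(G)$. So a linear relation splits according to $\sigma$ and to the class of $a$ modulo the Lagrangian spanned by the curves. The elements of this Lagrangian modulo $r$ act by distinct characters of $\chi$, hence the relation is trivial. \ep

We return to the setting of the introduction. Thus $V=V_k(\Sigma;\vec\lambda)$ is a block for $\SL_r$, with $g\geq5$ and $k$ large. If $N=0$ we add a point of weight $0$.

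\begin{proposition}\label{square}
The commutant of $\Gamma_H$ in $V\otimes V$ is spanned by $(H\times H)\rtimes\mathfrak S_2$.
\end{proposition}

\bp We view $V\otimes V$ as a block for $G=\SL_r\times\SL_r$, whose weights we still denote by $\lambda_i$. Let $F$ commute with $\Gamma_H$. This group contains the group $\Gamma$ of $\Sigma\setminus D$. By factorization along $\partial D$ and Theorem \ref{onepoint},
$$F=\sum_{a,\sigma}w(a)\,\sigma\,z_{a,\sigma},\qquad z_{a,\sigma}\in\mathrm{Hom}\Big(\bigotimes\lambda_i,\bigotimes\sigma^{-1}\lambda_i\Big),$$
where $z_{a,\sigma}$ is inserted in $D$.

Split $\Sigma\setminus D$ into a pair of pants and two subsurfaces $\mathsf U,\mathsf U'$ of genus at least two. Their boundary labels $\kappa,\kappa'$ lie in $Q$. Let $p_i$ be the push of $\mathsf U$ around the $i$-th marked point, within the complement of $\mathsf U'$. It commutes with the $w(a)$ and with $\sigma$. It also commutes with Hecke modifications, since $\kappa$ centralizes $Z$. So $p_i\in\Gamma_H$. By Lemma \ref{independent} for $\mathsf U$ and $\mathsf U'$, each $z=z_{a,\sigma}$ commutes with $p_i$, for all $\kappa,\kappa'\in Q$. That is, $1_\kappa\otimes z$ intertwines the double braidings of $\kappa$ with $\lambda_i$ and with $\lambda_i'=\sigma^{-1}\lambda_i$.

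Bend the first leg of $z$, so as to view it as a morphism into $\lambda_1^*\otimes\lambda_1'$. The condition for $i=1$ says that its image centralizes every $\kappa\in Q$. These $\kappa$ form the centralizer of $Z$, so the image is a sum of simple currents, by the double centralizer theorem \cite{Mug}. Hence $z$ is uniquely a sum over $J\in Z$ of composites of morphisms
$$z_J:\lambda_2\otimes\dots\otimes\lambda_N\to J\lambda_2'\otimes\dots\otimes\lambda_N'$$
with fixed isomorphisms $\lambda_1\otimes J\simeq\lambda_1'$. Each $z_J$ satisfies the same condition for $i\geq2$. By induction, $z$ is a combination of Hecke modifications. So $F$ is a combination of symmetries of $V\otimes V$, that is, of elements of $(H\times H)\rtimes\mathfrak S_2$. \ep

\begin{theorem}\label{main1}
For every $r\geq2$ there is an integer $k_0(r)$ with the following property. For all $k\geq k_0(r)$, $g\geq5$, $N\geq0$ and $\vec\lambda$, the image of $\Gamma_H$ is Zariski dense in $\prod_\pi\mathrm{PGL}(M_\pi)$. Every endomorphism of $V$ commuting with a finite index subgroup of $\Mod(\Sigma)$ is a linear combination of elements of $H$.
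\end{theorem}

\bp Let $\mathcal G\subset\mathrm{GL}(V)$ be the Zariski closure of the group generated by $\Gamma_H$ and the scalars. It is reductive, by unitarity, and it lies in the centralizer $\mathcal K=\prod\mathrm{GL}(M_\pi)$ of $H$. By Proposition \ref{square}, $\mathcal G$ and $\mathcal K$ have the same invariants in $V^{\otimes2}\otimes(V^*)^{\otimes2}$. Hence they have the same commutant in $\End(V)$, and so the same submodules in it.

In particular $\mathrm{Lie}(\mathcal G)$ is an ideal of $\mathrm{Lie}(\mathcal K)$. It thus contains $\mathfrak{sl}(M_\pi)$, unless $\Gamma_H$ has finite projective image on $M_\pi$. This is excluded by Lemma \ref{infinite}, applied to $M_\pi\otimes M_\pi\subset V\otimes V$ after factorization along $\partial D$. This proves density, and also shows that $\dim M_\pi\geq2$.

A finite index subgroup of $\Gamma_H$ is still dense. The $M_\pi$ are therefore irreducible and pairwise non-isomorphic under it, which gives the last assertion. \ep

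Since the representation is unitary, the image is also dense in $\prod_\pi\mathrm{PU}(M_\pi)$ for the usual topology. Without marked points we obtain the following decomposition.

\begin{theorem}\label{main2}
Let $N=0$, $g\geq5$ and $k\geq k_0(r)$. Let $n$ be the number of divisors of $r/2$ if $r$ is even and $k$ is odd, and of $r$ otherwise. Then $V$ is the sum of $n$ (if $r=2$) or $2n$ (if $r\geq3$) pairwise non-isomorphic irreducible representations of $\Mod(\Sigma)$.
\end{theorem}

\bp By Lemma \ref{independent}, the $w(a)\sigma$, for $a$ modulo $r$ and $\sigma\in\Out(\SL_r)$, form a basis of the span of $H$. By Theorem \ref{main1}, the commutant is the $\Mod(\Sigma)$-invariant part of this span. By \eqref{heis},
$$w(a+rb)=(-1)^{k(r-1)a\cdot b}w(a).$$
If $k(r-1)$ is even, the invariant combinations of the $w(a)$ are spanned by the sums over the orbits of $\mathrm{Sp}_{2g}(\ZZ)$ in $(\ZZ/r)^{2g}$. These orbits correspond to the divisors of $r$. If $k(r-1)$ is odd, the $r$-th powers of twists force $a$ to be divisible by $2$, and the remaining orbits correspond to the divisors of $r/2$. So the commutant has dimension $n\,|\Out(\SL_r)|$.

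An orientation reversing involution $\iota$ of $\Sigma$ gives an anti-automorphism $w(a)\mapsto w(\iota a)$ which fixes the orbit sums. Hence they commute with each other. They also commute with duality, which sends $w(a)$ to $w(-a)$. Thus the commutant is commutative, and the theorem follows. \ep

\paragraph{Some comments:} A lower bound on the level is necessary, since exceptional modular invariants, such as $E_6$ for $(r,k)=(2,10)$, give further flat endomorphisms \cite{AF}. Our proof does not provide a value for $k_0(r)$. Theorem \ref{support} holds in every genus. The hypothesis on $g$ enters in Proposition \ref{handle} and in the construction of $v_0$, and we leave the genera $2$, $3$ and $4$ open.

\end{document}
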